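\documentclass[12pt]{article}
\usepackage[intlimits]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\w}{\omega}
\newcommand{\W}{\Omega}
\newcommand{\ti}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}
\newcommand{\con}{\mathrm{const}}

\newtheorem{thm}{Theorem}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ass}{Assumption}
\newtheorem{dfn}{Definition}

\renewcommand{\theparagraph}{\thesection.\arabic{paragraph}}

\title{Massless particles, null asymptotes\\ and Haag-Ruelle theory in odd dimensions}
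\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that massless particles have a scattering theory in every spacetime dimension greater than two, although in odd dimensions the Huygens principle fails. The Wightman axioms alone give many-particle states with Fock structure and a Poincar\'e invariant scattering operator. For bounded local fields the asymptotic fields exist, in addition, on all states of finite energy.
\end{abstract}

\section{Introduction}\label{int}

Particles with an isolated mass hyperboloid can be combined into scattering states by the classical theorem of Haag and Ruelle \cite{ha58}, \cite{ru62}. For massless particles the proof of that theorem fails at its first step. The lightcone borders on the continuous part of the energy-momentum spectrum, so in general no smeared field creates a pure one-particle vector. Such vectors are reached only as ergodic limits, with no control of the rate, and Cook's method does not apply. In four dimensions this difficulty was overcome by Buchholz \cite{bu75}, \cite{bu77}. He smears a local operator with a solution of the wave equation which vanishes inside a future lightcone. The approximating operators then commute with everything localized in that cone, and their convergence on the vacuum spreads to a dense set of vectors.

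The vanishing of the solution is the Huygens principle, and it holds only in even spacetime dimensions. In odd dimensions a wave leaves behind a tail which fills the cone, and a collision theory for massless particles has been missing. The recent review \cite{he26}, written in the Wightman framework, names this case among the open questions of the subject. The question matters most in $2+1$ dimensions, where continuous symmetries can be spontaneously broken, as was shown for the multi-component $\phi^4$ model in \cite{fr76}. The particles which accompany the breaking are massless.

Methods independent of the Huygens principle have so far needed additional hypotheses. For a massive particle embedded in the continuum one imposes a regularity condition on the mass spectrum \cite{dy05}, \cite{he14}. Duch and Herdegen \cite{du15} use a condition of the same type, together with a cluster assumption, for weakly nonlocal massless bosons in four dimensions; in the local case they remove it by the method of Buchholz. The four-dimensional theory was further simplified by Alazzawi and Dybalski \cite{al17}. These four works deal with bounded operators. In this article we construct the scattering states of massless bosons and fermions in every dimension greater than two, for bounded or unbounded local fields, with no condition on the spectrum near the lightcone.

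Our starting point is the idea of Herdegen \cite{he14} to dispense with classical wave packets. The field is averaged directly over a surface receding to infinity, the average is controlled by spacelike (anti-)commutativity, and the mass shell appears only afterwards, through the stationary phase method. For massive particles the surfaces are hyperboloids. In \cite{du15} they were replaced, in four dimensions, by spheres on the lightcone, and we adopt this smearing. It has no tail in any dimension.

In Section \ref{asymp} we bound all vacuum moments of such averages by a counting argument, and show that asymptotically they obey Wick's formula. Section \ref{foutr} identifies the one-particle limits. The main result is Theorem \ref{main} in Section \ref{hrtheory}. Its proof rests on the fact that two different null rays are spacelike separated far from the vertex, whatever the ratio of the two distances. The approximating operators therefore (anti-)commute for independent values of their limiting parameters. An inequality of H\"older type then reduces the convergence of their products to the convergence of one-particle vectors, for which no rate is needed. In Section \ref{bounded} we show that for bounded fields the limits exist on all states of finite energy and are free fields there. Section \ref{model} illustrates the role of the parity of the dimension.

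Several of the tools have earlier sources. The use of commuting factors in place of Cook's method, and the factorization of expectation values by positivity of energy, go back to the theory of waves in two dimensions \cite{bu75'}. Uniform bounds on vacuum moments were obtained in four dimensions in \cite{bu77}. The mechanism behind Wick's formula is that of the central limit theorem for fluctuation operators \cite{go89}. The energy bound of Section \ref{bounded} adapts those of \cite{bu90}, \cite{he14'}, \cite{du15} to arbitrary dimension, and we combine it with the lightcone argument of Buchholz as is done in \cite{du15}, \cite{al17}.

Appendix \ref{holder} contains the H\"older inequality. Appendix \ref{deccor} gives an elementary estimate of correlations, in the spirit of \cite{ar62}.

\section{Asymptotic relations}\label{asymp}

Spacetime is the Minkowski space $M$ of dimension $s+1$, with $s\geq2$, and $V_+$ is the open future lightcone. We fix a unit, future-pointing timelike vector $e$, write $x=(x^0,\vec{x})$ in a frame with this time axis, and put
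\begin{equation*}
 \si=(s-1)/2\,.
\end{equation*}
The unit sphere in space is denoted by $\Sp$, its surface measure by $dv$, and the norm in $L^2(\Sp,dv)$ by $\|f\|_2$. For $v\in\Sp$ we put $l_v=(1,v)$. We identify $v$ with the null ray through $l_v$, so that a function on $\Sp$ has a meaning for every choice of $e$.

\begin{ass}\label{vac}
Translations act in a Hilbert space $\Hc$ by a continuous unitary representation $U(x)=\exp(iP\cdot x)$ with spectrum in $\ov{V_+}$. Their invariant vectors are the multiples of a unit vector $\W$. A unitary involution $\Gamma$ commutes with $U$ and leaves $\W$ fixed.
\end{ass}

We write $H=P\cdot e$, $A(x)=U(x)AU(-x)$ and $\<A\>=(\W,A\W)$. The projection $E_\W$ onto $\mathbb{C}\W$ is also the projection onto the kernel of $H$. An operator is even if it commutes with $\Gamma$, odd if it anticommutes with $\Gamma$, and homogeneous in either case. The bracket $[A,B]_\pm$ is the anticommutator if both operators are odd, and the commutator otherwise. The symbol $A^\sharp$ stands for $A$ or $A^*$.

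\begin{ass}\label{loc}
$\F$ is a unital *-algebra of operators on the dense domain $\D=\F\W$, stable under conjugation by $\Gamma$ and by $U(x)$, with the following properties.\\
(i) For $\Psi_i\in\F$ the vector $\Psi_1(x_1)\ldots\Psi_m(x_m)\W$ is a smooth function of the points $x_i$. For $\Psi\in\F$ the derivatives $\p_\mu\Psi$ of $\Psi(x)$ at $x=0$ belong to $\F$, and so do the integrals $\int\Psi(x)\,d\nu(x)$ with compactly supported complex measures $\nu$.\\
(ii) For each pair of homogeneous $\Psi_1,\Psi_2\in\F$ there is $\rho>0$ such that
\begin{equation}\label{floc}
 [\Psi_1,\Psi_2(a)]_\pm=0\quad\text{for}\quad|\vec{a}|-|a^0|\geq\rho\,.
\end{equation}
\end{ass}
\noindent
As observed in \cite{he14}, the identity
\begin{equation}\label{ident}
 |\vec{a}|-|a^0|=-a^2/(|\vec{a}|+|a^0|)
\end{equation}
shows that a change of the frame only changes $\rho$. Integrals as in (i) may be interchanged with multiplication by elements of $\F$, since these have adjoints defined on $\D$.

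There are two standard examples. In a Wightman theory with a unique vacuum and normal commutation relations, $\F$ is spanned by $1$ and by the products of $m$ fields smeared with functions in $C_0^\infty(M^m)$, $m\geq1$. For a net of local von Neumann algebras with a unique, cyclic vacuum, $\F$ consists of the local operators which are norm-smooth under translations.

\begin{dfn}\label{smear}
Let $\Delta$ be the spatial Laplacian, and for $k\geq0$ let
\begin{equation*}
 \F_k=\{\p_0^k\Delta^s\Psi\mid\Psi\in\F\}\,.
\end{equation*}
For $\Psi\in\F$, $f\in L^2(\Sp)$ and $r,R,w>0$ we put
\begin{equation}\label{fsmear}
 \Psi[r,f]=\Big(\frac{r}{2\pi}\Big)^{\si}\int\Psi(rl_v)f(v)\,dv\,,\qquad
 \Psi[R,w,f]=\frac{1}{w}\int_R^{R+w}\Psi[r,f]\,dr\,.
\end{equation}
\end{dfn}
\noindent
The spaces $\F_k$ decrease with $k$, and are stable under translations and conjugation. We also have $\Psi[r,f]^*=\Psi^*[r,\ov{f}]$.

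\begin{lem}\label{disj}
Let $\Psi_1,\Psi_2\in\F$ be homogeneous, and let $f_1,f_2$ vanish outside disjoint compact sets. Then there is $R_0$ such that
\begin{equation}
 \big[\Psi_1[r_1,f_1]^\sharp,\Psi_2[r_2,f_2]^\sharp\big]_\pm=0\quad\text{for all}\quad r_1,r_2\geq R_0\,.
\end{equation}
This remains true if the two operators are defined with different time axes.
\end{lem}
\begin{proof}
The null vectors $l_1,l_2$ which occur in the two integrals range over compact sets on which $l_1\cdot l_2\geq c>0$. For $a=r_2l_2-r_1l_1$ we have $-a^2\geq2cr_1r_2$ and $|\vec{a}|+|a^0|\leq\con\,(r_1+r_2)$. By \eqref{ident}, $|\vec{a}|-|a^0|$ exceeds a fixed positive multiple of $\min\{r_1,r_2\}$, and \eqref{floc} applies.
\end{proof}

In the next theorem $\pi$ runs over the partitions of $\{1,\ldots,m\}$ into pairs $(i,j)$ with $i<j$. We denote by $\varepsilon(\pi)$ the sign of the permutation which the odd operators undergo when the partners are brought together. For odd $m$ there are no such partitions.

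\begin{thm}\label{moments}
Let $m\geq2$, $k>(s-1)m$ and $w\geq0$. Let $\Psi_1,\ldots,\Psi_m\in\F_k$ be homogeneous, let $f_i$ be bounded, and write $A_i=\Psi_i[r_i,f_i]$. Then the following holds, uniformly in $r_1,\ldots,r_m\in[R,R+w]$.\\
(i) For $R\geq1$ we have $|\<A_1\ldots A_m\>|\leq\con$.\\
(ii) For $R\to\infty$ we have
\begin{equation}\label{wick}
 \<A_1\ldots A_m\>-\sum_\pi\varepsilon(\pi)\prod_{(i,j)\in\pi}\<A_iA_j\>\to0\,.
\end{equation}
Moreover, if $\Psi\in\F_k$ with $k>2(s-1)$, then
\begin{equation}\label{l2}
 \|\Psi[r,f]\W\|\leq\con\,\|f\|_2\quad\text{for}\quad r\geq1\,.
\end{equation}
\end{thm}
\begin{proof}
Constants in this proof may depend on $w$, but not on $R$ or $r_i$. Write $\Psi_i=\p_0^kB_i$ with homogeneous $B_i\in\F$, and choose $\rho$ common to all pairs formed from $\Psi_i^\sharp$ and $B_i^\sharp$. Put $x_i=r_il_{v_i}$. As integration variables we use the points $y_i=Rv_i$ on the sphere of radius $R$, with the measure $dy_i=R^{2\si}dv_i$. Then
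\begin{equation}\label{G}
 \<A_1\ldots A_m\>=R^{-\si m}\int G(y)\prod_i\varphi_i(y_i)\,dy\,,\quad
 G(y)=\<\Psi_1(x_1)\ldots\Psi_m(x_m)\>\,,
\end{equation}
where the functions $\varphi_i(y_i)=(r_i/2\pi R)^\si f_i(v_i)$ are uniformly bounded. The sum in \eqref{wick} is given by the same integral, with $G$ replaced by
\begin{equation*}
 G_0(y)=\sum_\pi\varepsilon(\pi)\prod_{(i,j)\in\pi}\<\Psi_i(x_i)\Psi_j(x_j)\>\,.
\end{equation*}
We note that $|x_i^0-x_j^0|\leq w$ and $|\vec{x}_i-\vec{x}_j|\geq|y_i-y_j|$. Thus operators placed at $x_i+te$ and at $x_j$ (anti-)commute for $|t|\leq|y_i-y_j|-\rho-w$.

(i) Denote $\ell(y)=\max_i\min_{j\neq i}|y_i-y_j|$. We claim that
\begin{equation}\label{Gdecay}
 |G(y)|+|G_0(y)|\leq\con\,(1+\ell(y))^{-k}\,.
\end{equation}
Both functions are bounded by Lemma \ref{equal} of Appendix \ref{holder}, so let $\ell(y)\geq2(\rho+w)$. Choose $i$ at which the maximum is attained, and move $\Psi_i(x_i)$ to the far left. This gives $G=\pm\<(\p_0^kB_i)(x_i)Y\>$, where $Y$ is the product of the other factors. The norms $\|Y^\sharp\W\|$ are uniformly bounded, again by Lemma \ref{equal}. The estimate \eqref{cauchy} of Appendix \ref{deccor}, with $\tau=\ell(y)/2$, gives \eqref{Gdecay} for $G$. The case $m=2$ of this bound, applied in each term to the pair containing $i$, gives it for $G_0$.

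The intersection of the sphere with a ball of radius $L$ has measure at most $\con\,L^{2\si}$. Fix a graph on $\{1,\ldots,m\}$ with $q$ connected components, and integrate along a spanning forest. We find that the set of those $y$ for which all the edges have length at most $L$ has measure at most
\begin{equation}\label{vol}
 \con\,R^{2\si q}L^{2\si(m-q)}\,.
\end{equation}
If $\ell(y)\leq L$, the graph which joins points at distance at most $L$ has no isolated vertex, so $q\leq m/2$. For $L\geq1$ the set $\{\ell\leq L\}$ therefore has measure at most $\con\,R^{\si m}L^{2\si m}$. Summing over the shells $2^jL<\ell\leq2^{j+1}L$, and using $k>2\si m$, we obtain
\begin{equation}\label{tail}
 R^{-\si m}\int_{\ell>L}\big(|G|+|G_0|\big)\,dy\leq\con\,L^{2\si m-k}\,.
\end{equation}
With $L=1$ these two estimates prove (i).

(ii) Fix $L\geq1$ and $K>L+\rho+w$. For $y$ with $\ell(y)\leq L$ consider the graph which joins points at distance at most $K$. It has no isolated vertex. If it has a component with three or more vertices, then $q\leq(m-1)/2$. By \eqref{vol} all such $y$ contribute $O(R^{-\si})$ to $R^{-\si m}\int|G-G_0|\,dy$, for fixed $K$.

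For the remaining $y$ the graph is a pairing $\pi$. The partners are at distance at most $L$, and different pairs are at distance greater than $K$. Hence $G=\varepsilon(\pi)\<C_1\ldots C_{m/2}\>$, where each $C_a$ is the product $\Psi_i(x_i)\Psi_j(x_j)$ over one pair. The vectors $C_a^*\W$ are translates of vectors from a compact set, which does not depend on $R$ or $K$. We apply the estimate \eqref{cluster} with $A=C_1$, $Y=C_2\ldots C_{m/2}$, $\tau=K-\rho-w$ and $T=\sqrt{\tau}$, and repeat this for the other factors. The norms in that estimate are bounded by Lemma \ref{equal}. It follows that $G$ differs from $\varepsilon(\pi)\prod_a\<C_a\>$ by a quantity which tends to zero for $K\to\infty$, uniformly in $R$ and $y$. The same is true for $G_0$, because each of its other terms has a factor $O(K^{-k})$. Thus $|G-G_0|\leq\delta_L(K)$ on this set, with $\delta_L(K)\to0$ for $K\to\infty$. Altogether,
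\begin{equation*}
 \limsup_{R\to\infty}R^{-\si m}\int|G-G_0|\,dy\leq\con\,\big(L^{2\si m-k}+L^{2\si m}\delta_L(K)\big)\,.
\end{equation*}
Letting first $K$ and then $L$ tend to infinity we obtain \eqref{wick}.

Finally, take $m=2$ and $w=0$. The kernel $(1+|y_1-y_2|)^{-k}$ in \eqref{Gdecay} is integrable over the sphere, uniformly in its radius. The inequality $2|f(v_1)f(v_2)|\leq|f(v_1)|^2+|f(v_2)|^2$ then gives \eqref{l2} for homogeneous $\Psi$, and so for all $\Psi\in\F_k$.
\end{proof}

\noindent
{\bf Remark}\ \ No rate of clustering has been used for the products $C_a$. The time derivatives are needed only to suppress configurations with an isolated point. The condition $\si>0$ is what suppresses triple coincidences, and this step fails in two spacetime dimensions.

\section{Fourier transforms and a massless particle}\label{foutr}

Let $E_1$ be the spectral projection of $P$ for the set $\{p\mid p^2=0,\ p^0>0\}$. We call $\Hc_1=E_1\Hc$ the space of one massless particle. On $\Hc_1$ we have $|\vec{P}|=H$, and the direction $\hat{P}=\vec{P}/H$ takes values in $\Sp$. For $\Psi=\p_0^k\Delta^sB\in\F_k$ and smooth $f$ we define
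\begin{equation}\label{psi}
 \psi(\Psi,f)=e^{i\pi\si/2}H^{-\si}f(\hat{P})E_1\Psi\W
 =e^{i\pi\si/2}i^k(-1)^sH^{k+2s-\si}f(\hat{P})E_1B\W\,.
\end{equation}

\begin{pr}\label{one}
For $\Psi\in\F_k$ and smooth $f$ we have, in the norm of $\Hc$,
\begin{equation}
 \lim_{R,w\to\infty}\Psi[R,w,f]\W=\psi(\Psi,f)\,.
\end{equation}
\end{pr}
\begin{proof}
We have $\Psi[r,f]\W=F_r(P)\Psi\W$, where
\begin{equation*}
 F_r(p)=\Big(\frac{r}{2\pi}\Big)^\si e^{irp^0}\int f(v)e^{-ir\vec{p}\cdot v}\,dv\,.
\end{equation*}
Put $\hat{p}=\vec{p}/|\vec{p}|$. The stationary phase formula on the sphere (\cite{ho90}, Section 7.7) gives, for $r|\vec{p}|\geq1$ and uniformly in $\hat{p}$,
\begin{equation*}
 |\vec{p}|^{\si}F_r(p)=e^{i\pi\si/2}e^{ir(p^0-|\vec{p}|)}f(\hat{p})
 +e^{-i\pi\si/2}e^{ir(p^0+|\vec{p}|)}f(-\hat{p})+O\big((r|\vec{p}|)^{-1}\big)\,.
\end{equation*}
For $r|\vec{p}|\leq1$ the lhs is obviously bounded, so it is bounded for all $r$ and $p$. The mean of $e^{ir\mu}$ over $[R,R+w]$ has modulus at most $2/(w|\mu|)$ if $\mu\neq0$. Let $p\in\ov{V_+}$ and $\vec{p}\neq0$. The mean of $|\vec{p}|^\si F_r(p)$ then tends to $e^{i\pi\si/2}f(\hat{p})$ if $p^2=0$, and to zero otherwise. Because of the Laplacian in the definition of $\F_k$, we have $\Psi\W=|\vec{P}|^\si\xi$ for a vector $\xi$ with no spectral weight at $\vec{p}=0$. Dominated convergence completes the proof.
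\end{proof}

The involution $\Gamma$ splits $\Hc_1$ into a bosonic and a fermionic part. Let $\Hc_F$ be the Fock space over $\Hc_1$, symmetric in the first part and antisymmetric in the second. We denote its vacuum by $\W_F$, and its creation and annihilation operators by $a^*(\psi)$ and $a(\psi)$.

\begin{pr}\label{total}
Let $n\geq1$ and $k>2(s-1)$. Consider the vectors
\begin{equation}\label{fockv}
 a^*(\psi_1)\ldots a^*(\psi_n)\W_F\,,\qquad\psi_i=\psi(\Psi_i,f_i)\,,
\end{equation}
with homogeneous $\Psi_i\in\F_k$ and smooth $f_i$ with pairwise disjoint supports. They span a dense subspace of the $n$-particle space.
\end{pr}
\begin{proof}
First, the vectors $\psi(\Psi,1)$ with $\Psi\in\F_k$ are dense in $\Hc_1$. Indeed, let $\Phi\in\Hc_1$ be orthogonal to them, and let $E_H$ be the spectral measure of $H$. As $\F$ is stable under time translations, the finite measure $\w^{k+2s-\si}(\Phi,E_H(d\w)B\W)$ has vanishing Fourier transform for each $B\in\F$. Since $\Phi$ has no weight at $\w=0$, it is orthogonal to $\F\W$, and so $\Phi=0$.

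Next, put $\phi_i=\psi(\Psi_i,1)$, so that $\psi(\Psi_i,f)=f(\hat{P})\phi_i$. By \eqref{l2} and Proposition \ref{one} we have $\|f(\hat{P})\phi_i\|\leq\con\|f\|_2$. The spectral measure of $\hat{P}$ in $\phi_i$ is therefore bounded by a multiple of $dv$. Take a smooth, nonnegative partition of unity $\{\chi_\al\}$ on $\Sp$ with supports of diameter at most $\ep$, and expand
\begin{equation*}
 \phi_1\otimes\ldots\otimes\phi_n=\sum_{\al_1,\ldots,\al_n}\chi_{\al_1}(\hat{P})\phi_1\otimes\ldots\otimes\chi_{\al_n}(\hat{P})\phi_n\,.
\end{equation*}
The terms in which two supports meet add up to a function of the $n$ directions applied to the lhs. This function takes values in $[0,1]$, and vanishes unless two directions are within $2\ep$ of each other. The sum of these terms thus tends to zero with $\ep$. The other terms give, after (anti-)symmetrization, multiples of vectors \eqref{fockv}.
\end{proof}

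\section{Haag-Ruelle construction}\label{hrtheory}

By a symmetry we mean a unitary $V$ which fixes $\W$, commutes with $\Gamma$, and satisfies $V\F V^*=\F$ and $VU(x)V^*=U(\Lambda x)$ for some orthochronous Lorentz transformation $\Lambda$. This includes translations, internal symmetries and, if they are implemented, Lorentz transformations. A symmetry leaves $\Hc_1$ invariant, and we denote by $V_F$ the second quantization of its restriction to $\Hc_1$.

\begin{thm}\label{main}
Let Assumptions \ref{vac} and \ref{loc} hold in a spacetime of dimension $s+1\geq3$.\\
(i) Let $n\geq1$ and $k\geq2^{n+2}s$. Let $\Psi_1,\ldots,\Psi_n\in\F_k$ be homogeneous, and let $f_1,\ldots,f_n$ be smooth, with pairwise disjoint supports. Then the strong limit
\begin{equation}\label{many}
 \Xi=\lim\Psi_1[R_1,w_1,f_1]\ldots\Psi_n[R_n,w_n,f_n]\W
\end{equation}
exists when all $R_i$ and $w_i$ tend independently to infinity.\\
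(ii) There is a unique isometry $W^\out:\Hc_F\to\Hc$ such that $W^\out\W_F=\W$ and, for all data as in (i),
\begin{equation}\label{wave}
 W^\out a^*(\psi_1)\ldots a^*(\psi_n)\W_F=\Xi\,,\qquad\psi_i=\psi(\Psi_i,f_i)\,.
\end{equation}
(iii) $W^\out$ does not depend on the time axis $e$, and $VW^\out=W^\out V_F$ for every symmetry $V$.
\end{thm}
\noindent
By Proposition \ref{total}, the dependence of $k$ on $n$ does not restrict the set of states which can be approximated. The proof takes up Paragraphs \ref{hrest} to \ref{hrcov}.

\paragraph{}\label{hrest}
Write $A_j(r)=\Psi_j[r,f_j]$, and choose $R_0\geq1$ as in Lemma \ref{disj}, common to all pairs. Fix $i$, and put $Y=\prod_{j\neq i}A_j(r_j)$ with arbitrary $r_j\geq R_0$. Let $D$ be the difference of two averages of $A_i(r)$, both over radii $r\geq R_0$. Then
\begin{equation}\label{key}
 \|YD\W\|\leq\con\,\|D\W\|^{1/2}\,,
\end{equation}
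with a constant independent of the radii and of the two averages.

To prove this we note that $Y^*Y=\prod_{j\neq i}A_j(r_j)^*A_j(r_j)$. We apply Lemma \ref{hol} of Appendix \ref{holder} to the operators $X_j=A_j(r_j)^*A_j(r_j)$ for $j\neq i$, and $X_i=A_i(r)$. Each expectation value on the rhs of \eqref{fhol} involves at most $2^{n+2}$ smeared fields, all taken at \emph{one and the same} radius. These expectation values are bounded by Theorem \ref{moments} (i) with $w=0$. Hence $\|Y^*YA_i(r)\W\|\leq c$ for all radii not smaller than $R_0$. Averaging over $r$ gives $\|Y^*YD\W\|\leq2c$, and so
\begin{equation*}
 \|YD\W\|^2=(D\W,Y^*YD\W)\leq2c\,\|D\W\|\,.
\end{equation*}

\paragraph{}\label{hrconv}
Consider the vector under the limit in \eqref{many} for two sets of parameters, with all $R_j\geq R_0$. We pass from one set to the other by changing one factor at a time. In each step we move the changed factor to the right, using Lemma \ref{disj}. The difference is then, up to a sign, an average over the $r_j$ of vectors $YD\W$. By \eqref{key} the two vectors differ in norm by at most
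\begin{equation*}
 \con\sum_i\big\|\big(\Psi_i[R_i,w_i,f_i]-\Psi_i[R'_i,w'_i,f_i]\big)\W\big\|^{1/2}\,.
\end{equation*}
This tends to zero by Proposition \ref{one}, which proves (i).

\paragraph{}\label{hrprod}
Let $\Xi$ and $\Xi'$ be two limits \eqref{many}, with $n$ and $n'$ factors, and let all their fields belong to $\F_k$ with $k\geq2^{\max\{n,n'\}+2}s$. Then
\begin{equation}\label{product}
 (\Xi,\Xi')=\big(a^*(\psi_1)\ldots a^*(\psi_n)\W_F,\,a^*(\psi'_1)\ldots a^*(\psi'_{n'})\W_F\big)\,.
\end{equation}

Indeed, write $\bar{A}_i=\Psi_i[R,w,f_i]$ and $\bar{A}'_j=\Psi'_j[R,w,f'_j]$, with common parameters. Put
\begin{equation*}
 Q(R,w)=\<\bar{A}_n^*\ldots\bar{A}_1^*\bar{A}'_1\ldots\bar{A}'_{n'}\>\,,
\end{equation*}
and let $Q_0(R,w)$ be the corresponding sum over pairings. For $R,w\to\infty$ we have $Q\to(\Xi,\Xi')$. In the same limit $\<\bar{A}_i^*\bar{A}'_j\>\to(\psi_i,\psi'_j)$ by Proposition \ref{one}, while for $i\neq j$
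\begin{equation*}
 \<\bar{A}'_i\bar{A}'_j\>\to\big(\psi({\Psi'_i}^*,\ov{f'_i}),\psi(\Psi'_j,f'_j)\big)=0\,,
\end{equation*}
because the supports are disjoint. Similarly $\<\bar{A}_i^*\bar{A}_j^*\>\to0$. So $Q_0$ tends to the rhs of \eqref{product}, which is given by Wick's formula in $\Hc_F$. On the other hand, averaging \eqref{wick} over the radii shows that $Q-Q_0\to0$ for $R\to\infty$ with any fixed $w$. Let now $w\to\infty$, with $R=R(w)$ growing fast enough. This shows that the limits of $Q$ and $Q_0$ coincide.

\paragraph{}\label{hriso}
By \eqref{product} with $n=n'$ and by Proposition \ref{total}, formula \eqref{wave} defines a unique isometry on each $n$-particle space. Proposition \ref{total} also shows that this isometry is determined by the fields from $\F_k$ with $k$ as large as we please. Then \eqref{product} implies that the ranges for different $n\geq1$ are orthogonal. They are orthogonal to $\W$ as well, by the same argument with $n'=0$ (for $n=1$ use $\psi_1\in\Hc_1$). This proves (ii).

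\paragraph{}\label{hrcov}
Let $e'$ be another time axis, and let primes now refer to it. Given $\Psi_i=\p_0^k\Delta^sB_i$ and $f_i$, put
\begin{equation*}
 \Psi'_i=(\p'_0)^k(\Delta')^sB_i\,,\qquad f'_i(v)=(l_v\cdot e')^{-(k+2s-\si)}f_i(v)\,.
\end{equation*}
On $\Hc_1$ we have $H'=(l_{\hat{P}}\cdot e')H$. Formula \eqref{psi} thus shows that the primed data, used in the primed frame, give exactly the same vectors $\psi_i$. The functions $f_i$ and $f'_i$ have the same support.

The estimate \eqref{key} remains valid if some factors of $Y$, and one of the two terms of $D$, are primed. This is because Lemma \ref{disj} admits different time axes, and Theorem \ref{moments} is applied to each factor separately, in its own frame. We may therefore replace the factors in \eqref{many} by the primed ones, one at a time. In each step $D\W\to0$, so the limit does not change. Hence $W^\out$ is independent of $e$.

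Finally, conjugation by a symmetry $V$ takes the operators of Definition \ref{smear} for the axis $e$ into operators of the same kind for the axis $\Lambda e$. By Proposition \ref{one} the new one-particle vectors are $V\psi_i$. So $V\Xi$ is the scattering state built from the vectors $V\psi_i$, which proves (iii). \qed

\bigskip\noindent
{\bf Remark}\ \ If $rl_v$ is replaced by $-rl_v$ in Definition \ref{smear}, the only change in the above formulas is that $e^{i\pi\si/2}$ in \eqref{psi} becomes $e^{-i\pi\si/2}$. One obtains an isometry $W^\inn$. The scattering operator $S=(W^\out)^*W^\inn$ is a contraction on $\Hc_F$ and commutes with all $V_F$. It is unitary if and only if $W^\inn$ and $W^\out$ have the same range.

\section{Bounded fields}\label{bounded}

In this section we assume in addition that the elements of $\F$ are bounded. As their derivatives are bounded too, they are norm-smooth under translations. The limits can now be taken on all states of finite energy, whatever else these states contain. We shall need the following result of Buchholz (\cite{bu90}, Lemma 2.1), in the form used in \cite{he14}.

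\begin{lem}\label{buch}
If $X$ is bounded and $\Pi$ is the orthogonal projection onto the kernel of $X^q$, then $\|X^\sharp\Pi\|^2\leq q\,\|[X,X^*]\|$.
\end{lem}

\begin{pr}\label{energy}
For $\Psi\in\F_s$, all $f\in L^2(\Sp)$ and all $r>0$ we have
\begin{equation}\label{fenergy}
 \|\Psi[r,f](1+H)^{-1}\|\leq\con\,\|f\|_2\,.
\end{equation}
\end{pr}
\begin{proof}
We may take $\Psi$ homogeneous. For a Schwartz function $g$ on the line denote
\begin{gather*}
 B(g)=\int g(t)B(te)\,dt\,,\qquad\ti{g}(\w)=\int g(t)e^{i\w t}\,dt\,,\\
 N(g)=\int|g(t)|(1+|t|)^{s-1}\,dt\,.
\end{gather*}
Let $B\in\F$ be homogeneous and put $X=B(g)[r,f]$. The operators $B(te+rl_v)$ and $B^*(t'e+rl_{v'})$ (anti-)commute unless $r|v-v'|<\rho+|t-t'|$. For fixed $v$ the set of such $v'$ has measure at most $\con\,r^{-2\si}(\rho+|t-t'|)^{s-1}$. Using $2|f(v)f(v')|\leq|f(v)|^2+|f(v')|^2$ we find
\begin{equation*}
 \|[X,X^*]_\pm\|\leq\con\,N(g)^2\|f\|_2^2\,.
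\end{equation*}
Suppose that $\ti{g}$ is supported in $\w\leq-\delta$ or in $\w\geq\delta$, with $\delta>0$, and let $E_\la=E_H([0,\la])$. Then $X$ or $X^*$ lowers the energy by at least $\delta$, so its $q$-th power annihilates $E_\la\Hc$ for $q>\la/\delta$. For even $X$ we use Lemma \ref{buch}, and for odd $X$ the inequality $\|X\|^2\leq\|XX^*+X^*X\|$. In both cases
\begin{equation}\label{piece}
 \|XE_\la\|\leq\con\,(1+\la/\delta)^{1/2}N(g)\|f\|_2\,.
\end{equation}

Choose $\eta$ such that $\ti{\eta}\in C_0^\infty((1/2,2))$ and $\sum_{j\in\mathbb{Z}}\ti{\eta}(2^{-j}\w)=1$ for $\w>0$. Put $\eta_j^\pm(t)=2^j\eta(\pm2^jt)$. The sum of $\eta_j^++\eta_j^-$ over $|j|\leq J$ is $\chi_J-\chi_{-J-1}$, where $\chi_j(t)=2^j\chi(2^jt)$ and $\chi$ is a Schwartz function with integral one. For $J\to\infty$ we have $\Psi(\chi_J)\to\Psi$ in norm. Also $\Psi(\chi_{-J-1})\to0$, because $\Psi$ is a time derivative. Thus $\Psi=\sum_{j,\pm}\Psi(\eta_j^\pm)$.

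Write $\Psi=\p_0^sB$. For $j\leq0$ we have $\Psi(\eta_j^\pm)=B(g)$, where $(-1)^sg$ is the $s$-th derivative of $\eta_j^\pm$. For $j>0$ we have $\Psi(\eta_j^\pm)=(\p_0\Psi)(g)$, where $g$ is the Schwartz primitive of $-\eta_j^\pm$. In both cases $N(g)\leq\con\,2^{-|j|}$ by scaling, and \eqref{piece} applies with $\delta=2^{j-1}$. Summation over $j$ gives $\|\Psi[r,f]E_\la\|\leq\con\,(1+\la)^{1/2}\|f\|_2$. A dyadic decomposition of the spectrum of $1+H$ now yields \eqref{fenergy}.
\end{proof}

Let $\D_\infty$ be the intersection of the domains $D(H^m)$, $m\geq1$.

\begin{thm}\label{fields}
Let $\Psi,\Psi_1,\Psi_2\in\F_s$ be homogeneous, and let $f,f_1,f_2\in L^2(\Sp)$.\\
(i) For every $\Phi\in D(H)$ there exists the strong limit
\begin{equation}
 \Psi^\out[f]\Phi=\lim_{R,w\to\infty}\Psi[R,w,f]\Phi\,.
\end{equation}
The limit operators leave $\D_\infty$ invariant. On $\D_\infty$, products of the approximating operators converge strongly to the products of their limits.\\
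(ii) On $\D_\infty$ the field $x\mapsto U(x)\Psi^\out[f]U(-x)$ satisfies the wave equation, and
\begin{equation}\label{ccr}
 \big[\Psi_1^\out[f_1],\Psi_2^\out[f_2]\big]_\pm
 =\big\<\big[\Psi_1^\out[f_1],\Psi_2^\out[f_2]\big]_\pm\big\>\,1\,.
\end{equation}
\end{thm}
\begin{proof}
(i) Let $B\in\F$ be homogeneous, and let $\rho$ be the constant in \eqref{floc} for $\Psi$ and $B$. For $r\geq t\geq\rho$ the vector $a=te-rl_v$ satisfies $|\vec{a}|-|a^0|=t\geq\rho$. Therefore
\begin{equation}\label{future}
 \Psi[R,w,f]B(te)\W=\pm B(te)\Psi[R,w,f]\W\quad\text{for}\quad R\geq t\geq\rho\,.
\end{equation}
For smooth $f$ the rhs converges by Proposition \ref{one}.

Let $\D_0$ be the span of these vectors $B(te)\W$, for all $B$ and $t\geq\rho$. Then $(1+H)^m\D_0$ is dense for each $m$. Indeed, let $\Phi$ be orthogonal to it. The function $t\mapsto(\Phi,e^{itH}(1+H)^mB\W)$ extends analytically to the upper half-plane and vanishes on a half-line, so it vanishes identically. The measure $(\Phi,E_H(d\w)B\W)$ is then zero for all $B$, and $\Phi=0$. The same argument applies if $\rho$ is chosen common to finitely many fields $\Psi$.

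By \eqref{fenergy} the convergence now extends to all $\Phi\in D(H)$ and all $f\in L^2(\Sp)$. Next, we have $[H,\Psi[r,f]]=-i(\p_0\Psi)[r,f]$, with $\p_0\Psi\in\F_s$. By iteration,
\begin{equation}\label{higher}
 \|(1+H)^m\Psi[R,w,f]\Phi\|\leq\con\,\|f\|_2\|(1+H)^{m+1}\Phi\|\,,
\end{equation}
and for $\Phi\in\D_\infty$ the convergence holds in each of the norms $\|(1+H)^m\,\cdot\,\|$. This proves the rest of (i).

(ii) By \eqref{future}, a limit operator which annihilates $\W$ vanishes on $\D_0$, and so on $D(H)$. This applies to $(\Box\Psi)^\out[f]$, since $P^2E_1=0$, and gives the wave equation.

Denote the lhs of \eqref{ccr} by $C$. If $f_1f_2=0$, then $C=0$. This follows from Lemma \ref{disj} when the two functions vanish outside disjoint compact sets, and in general by approximation in $L^2(\Sp)$ and \eqref{higher}.

For general $f_i$ we may assume, by \eqref{higher}, that they are bounded. Split $\Sp$ into finitely many Borel sets $\Sp_\al$ of measures $|\Sp_\al|\leq\ep$. Let $C_\al$ be defined as $C$, with both functions restricted to $\Sp_\al$. Then $C=\sum_\al C_\al$, and $\|C_\al\W\|\leq\con|\Sp_\al|$ by \eqref{higher}. The adjoint of $\Psi^\out[f]$ restricted to $\D_\infty$ is $(\Psi^*)^\out[\ov{f}]$, and the translate of $\Psi^\out[f]$ by $te$ is $\Psi(te)^\out[f]$. Thus for $\al\neq\beta$ the operators $C_\al^*$ and $C_\beta(te)$ (anti-)commute for \emph{all} $t$, and
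\begin{equation*}
 (C_\al\W,e^{itH}C_\beta\W)=\pm(C_\beta^*\W,e^{-itH}C_\al^*\W)\,.
\end{equation*}
The lhs is the Fourier transform of a measure on $[0,\infty)$, and the rhs of a measure on $(-\infty,0]$. Both measures are therefore concentrated at zero. Hence the vectors $(1-E_\W)C_\al\W$ are mutually orthogonal, and
\begin{equation*}
 \|(1-E_\W)C\W\|^2\leq\con\sum_\al|\Sp_\al|^2\leq\con\,\ep\,.
\end{equation*}
As $\ep$ is arbitrary, $C\W=\<C\>\W$.

As in \eqref{future}, $CB(te)\W=\pm B(te)C\W$ for $t$ large enough. If $C$ is even the sign is positive, and if $C$ is odd then $\<C\>=0$. So \eqref{ccr} holds on $\D_0$, and by \eqref{higher} on $\D_\infty$.
\end{proof}

\noindent
{\bf Remark}\ \ The vector \eqref{many} is now equal to $\Psi_1^\out[f_1]\ldots\Psi_n^\out[f_n]\W$. Here $k=s$ is enough for any number of factors, and the supports may overlap. Relation \eqref{ccr} holds on all of $\D_\infty$, with no assumption of asymptotic completeness.

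\section{A model}\label{model}

The free massless scalar field $\phi$ shows how our results are compatible with the failure of the Huygens principle. Let $\Psi=\p_0^k\Delta^s\phi(F)$, with real $F\in C_0^\infty(M)$, and let $f$ be real and smooth. The operator $\Psi[R,w,f]$ is linear in the field, so it equals $a^*(\xi)+a(\xi)$ with $\xi=\Psi[R,w,f]\W$. By Proposition \ref{one} it converges, on vectors with finitely many particles, to $a^*(\psi)+a(\psi)$ with $\psi=\psi(\Psi,f)$. The limits \eqref{many} are then the usual Fock vectors.

For $f=1$ we have $\psi=(-iH)^{-\si}\Psi\W$. In even spacetime dimensions $\si$ is an integer. For $k\geq\si$ this factor just removes $\si$ time derivatives, and the limit is again the field smeared with a compactly supported function. In odd dimensions the factor is a fractional integration in time, and the test function acquires a tail. The tail is thus carried by the limit, and not by the approximating operators. It does no harm, since the construction needs only the density of the resulting one-particle vectors.

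\section{Conclusions}

We have obtained the Haag-Ruelle theorem for massless bosons and fermions in all spacetime dimensions greater than two, which answers the question about odd dimensions raised in \cite{he26}. The hypotheses are locality, positivity of energy, a unique cyclic vacuum, and the regularity of fields which is part of the Wightman axioms. For bounded fields the asymptotic operators exist on all states of finite energy, where they satisfy the canonical relations.

The theorems do not assert that $\Hc_1$ is nonzero in a given model, nor that the scattering states are complete. They concern the vacuum representation and compactly localized fields, so particles with nonlocalizable charges are not covered. The method also does not remove the spectral condition for massive particles embedded in the continuum. Points on two timelike rays are spacelike separated only for a bounded range of the ratio of their proper times, and Lemma \ref{disj} has no counterpart there.

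\section*{Appendix}
\setcounter{section}{0}
\renewcommand{\thesection}{\Alph{section}}

\section{On products of commuting operators}\label{holder}

\begin{lem}\label{hol}
Let $X_1,\ldots,X_n\in\F$ be homogeneous, with $[X_i^\sharp,X_j^\sharp]_\pm=0$ for $i\neq j$. Then
\begin{equation}\label{fhol}
 \|X_1\ldots X_n\W\|^2\leq\prod_{i=1}^n\big\<(X_i^*X_i)^{2^i}\big\>^{2^{-i}}\,.
\end{equation}
\end{lem}
\begin{proof}
The operators $Q_i=X_i^*X_i$ are even and symmetric, and $Q_i$ commutes with $X_j^\sharp$ for $j\neq i$. So the lhs equals $\<Q_1\ldots Q_n\>$. By the Schwarz inequality this is at most $\<Q_1^2\>^{1/2}\<Q_2^2\ldots Q_n^2\>^{1/2}$. We apply the same step to the second factor, and continue, $n$ times in all.
\end{proof}

\begin{lem}\label{equal}
Let $\Psi_1,\ldots,\Psi_m\in\F$ be homogeneous and let $w\geq0$. Then the norm $\|\Psi_1(x_1)\ldots\Psi_m(x_m)\W\|$ is bounded on the set of all configurations with $|x_i^0-x_j^0|\leq w$.
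\end{lem}
\begin{proof}
Let $\rho$ be common to all pairs $\Psi_i^\sharp,\Psi_j^\sharp$, and join $i$ to $j$ if $|\vec{x}_i-\vec{x}_j|<\rho+w$. Up to a sign the product equals $X_1\ldots X_q$, where $X_a$ is the ordered product over the $a$-th connected component. These operators satisfy the assumptions of Lemma \ref{hol}. Each $X_a$ is a translate of a product whose arguments lie in a fixed compact set. By translation invariance and Assumption \ref{loc} (i), the rhs of \eqref{fhol} is bounded.
\end{proof}

\section{Decay of correlations}\label{deccor}

Denote $M_T=T^{-1}\int_0^Te^{itH}dt$. These operators commute with translations. By the mean ergodic theorem $M_T\to E_\W$ strongly for $T\to\infty$, and so uniformly on compact sets of vectors.

\begin{lem}
Let $A,Y\in\F$ be homogeneous, with $[A(te),Y]_\pm=0$ for $|t|<\tau$. Put $c=\max\{\|A^*\W\|\|Y\W\|,\|A\W\|\|Y^*\W\|\}$. Then
\begin{equation}\label{cauchy}
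 |\<(\p_0^kA)Y\>|\leq k!\,c\,\tau^{-k}\,,
\end{equation}
and for $0<T\leq\tau/2$
\begin{equation}\label{cluster}
 |\<AY\>-\<A\>\<Y\>|\leq2cT/\tau+\|(M_T-E_\W)A^*\W\|\,\|Y\W\|\,.
\end{equation}
\end{lem}
\begin{proof}
The function $F(t)=\<A(te)Y\>=(A^*\W,e^{-itH}Y\W)$ extends analytically to the lower half-plane. For real $|t|<\tau$ it coincides with $\pm(Y^*\W,e^{itH}A\W)$, which extends to the upper half-plane. Both extensions are continuous up to the real axis and bounded by $c$. By Morera's theorem they define an analytic function in the disc $|t|<\tau$. Cauchy's estimate at $t=0$ gives \eqref{cauchy}. It also gives $|F'(t)|\leq2c/\tau$ for $|t|\leq\tau/2$. Therefore $F(0)$ differs by at most $2cT/\tau$ from the mean of $F$ over $[0,T]$, which is $(M_TA^*\W,Y\W)$. Since $(E_\W A^*\W,Y\W)=\<A\>\<Y\>$, the estimate \eqref{cluster} follows.
\end{proof}

\end{document}
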